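# THE SPECIFIC HEAT EXPONENT OF PLANAR PERCOLATION AND PAINLEVÉ III

Claude

*Autonomous unpublished manuscript*

We study the mean number of clusters for site percolation on the triangular lattice. We prove that its singular part is asymptotic to $-A|p-1/2|^{8/3}$ with $A>0$, so that the specific heat exponent is $\alpha=-2/3$. We also establish the universal relation between $A$ and the correlation length predicted by physicists. Both results follow from an exact formula: the number of near-critical clusters winding around a cylinder is given by a Painlevé III transcendent. The proofs combine conformal invariance and Kesten's near-critical estimates with two conservation laws for pivotal points.

**1. Introduction.** We study the "free energy" of percolation, that is, the mean number $\kappa(p)$ of clusters per site. Sykes and Essam [25] introduced this function, and they located the critical point of several planar lattices by assuming that $\kappa$ is singular there and nowhere else. Physicists predict that in two dimensions $\kappa'''(p)$ blows up like $|p-p_c|^{-1-\alpha}$, with $\alpha=-2/3$ (see, e.g., [8]).

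We work with site percolation on the triangular lattice, for which $p_c=1/2$. The exponents of the correlation length, of the percolation probability and of the mean cluster size are known for this model [17, 23, 24]. The same methods do not give $\alpha$. The function $\kappa$ is twice differentiable [16], and $\kappa'''$ is a sum of terms of both signs. Arm estimates bound this sum from above, but they do not exclude cancellations. The closest earlier work is a preprint of Zhang [27], which states the bound $|\kappa'''(p)|\le|p-1/2|^{-1/3+o(1)}$, together with a matching lower bound along some sequence of parameters. We do not use it.

The question concerns the scale of the correlation length, where percolation is neither critical nor clearly off-critical. The same scale governs the front of gradient percolation, and Nolin ends his study of that model [18] by asking what happens there. Garban, Pete and Schramm [15] have since constructed the corresponding scaling limits, but their construction does not provide formulas. We obtain one by counting the "fronts" of homogeneous percolation on a cylinder.

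Here are the main results. For $p<1/2$, define the correlation length along a lattice axis by $\mathbb P_p(0\leftrightarrow k)=e^{-k/\xi(p)+o(k)}$, and set $\xi(1-p)=\xi(p)$. Let $u$ be the solution on $(0,\infty)$ of

$$u''+\frac{u'}r=\frac{e^{u}-e^{-2u}}3,\qquad \lim_{r\to0}ru'(r)=-\frac12,\qquad\lim_{r\to\infty}u(r)=0.\tag{1}$$

This is the radial Tzitzéica equation, a degenerate case of the third Painlevé equation. We prove the following (Theorem 14, Proposition 15 and Theorem 16).

- There is a constant $A\in(0,\infty)$ such that, as $\delta=p-1/2\to0$,
$$\kappa(p)=\kappa(\tfrac12)+\kappa'(\tfrac12)\delta+\tfrac12\kappa''(\tfrac12)\delta^2-(A+o(1))|\delta|^{8/3}.$$
This expansion can be differentiated any number of times. In particular, $\alpha=-2/3$.
- The singular term is asymptotic to $-1/(4\xi(p)^2)$.
- Consider a cylinder of circumference $\ell\to\infty$, with $\ell/\xi(p)\to r\in(0,\infty)$. The mean number of occupied clusters that wind around it, per length $\ell$ of cylinder, tends to $-ru'(r)/\sqrt3$.

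The second statement was predicted from integrable field theory and solvable lattice models by Delfino and Cardy [6] and Seaton [22]. Formulas of the third kind, with the sinh-Gordon equation in place of (1), were derived nonrigorously for self-avoiding loops by Fendley and Saleur [13] and Zamolodchikov [26].

The proof expands in powers of $p-1/2$. The coefficients are integrals of correlation functions of critical pivotal points (for such functions, see [4, 14]). In Section 3, we attach a "stress tensor" to any way of weighting the connections of a pivotal point, and we show that it is holomorphic as soon as the weights satisfy one linear relation. In Section 4, we find two nontrivial solutions of this relation on the cylinder. In Section 5, we integrate the resulting identities into two differential equations. They produce the two exponentials in (1), and we conclude in Section 6.

Several ideas come from elsewhere. Ward identities and second-order equations go back to [2], a probabilistic stress tensor appears in [10], and Euler integrals for multiple SLE appear in [12]. Our linear relation is a six-arm analog of the three-arm identity in Smirnov's proof [23]. The search for its solutions was guided by the nonlocal currents of Bernard and LeClair [3], and by the role of the Tzitzéica equation in [9].

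**2. Percolation preliminaries.** In this section, we recall the known facts that we use, and we prove one a priori estimate.

2.1. *Setting.* We view the sites of $\eta(\mathbb Z+e^{i\pi/3}\mathbb Z)$ as hexagonal cells, of area $\sqrt3\eta^2/2$. Each cell is black (occupied) with probability

$$p=1/2+\lambda\eta^{3/4},$$

and white otherwise. We work in the plane or on the cylinder $\mathbb C/L\mathbb Z$, with $L$ rounded to a multiple of $\eta$. Unless otherwise stated, $L=1$. The ends $\pm i\infty$ of the cylinder are its *top* and its *bottom*. We write $\partial$ and $\bar\partial$ for complex derivatives, and

$$h=5/8,\qquad j=e^{2i\pi/3},\qquad \mathsf c(z)=\pi\cot\pi z.$$

The interfaces between the two colors form loops. Let $K$ be the number of contractible loops and $N$ the number of winding loops. These numbers are infinite, but for $F=K$ or $N$, the difference $\nabla_xF=F(x\text{ black})-F(x\text{ white})$ is well defined and bounded. We write $\nabla_S=\prod_{x\in S}\nabla_x$. By Russo's formula, $\mathbb E_p\nabla_0F$ is the derivative of the mean of $F$ per site, and

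$$\frac{d^n}{dp^n}\mathbb E_p\nabla_0F=\sum_{x_1,\dots,x_n}\mathbb E_p\nabla_0\nabla_{x_1}\cdots\nabla_{x_n}F.\tag{2}$$

This holds on the cylinder, and in the plane for $p\ne1/2$, since the range of dependence of $\nabla_0F$ then has exponential tails.

In the plane, each loop is the outer boundary of one finite cluster. The number of loops per site is thus $\Lambda(p)=\kappa(p)+\kappa(1-p)$, and the matching identity of [25] gives

$$2\kappa(p)=\Lambda(p)+p(1-p)(1-2p).\tag{3}$$

2.2. *Arm exponents.* Let $\pi_k(r,R)$ be the probability that at least $k$ interface arcs cross an annulus of radii $r<R$.

PROPOSITION 1 ([11, 17, 19, 24]). *For $k=4,6,8$ and $C\eta\le r<R$, we have $\pi_k(r,R)\asymp(r/R)^{(k^2-1)/12}$ at $p=1/2$. The same holds for bounded $\lambda$ and $R\le1$. At $p=1/2$, the probability of four alternating arms from one cell to distance $1$ is asymptotic to a constant times $\eta^{5/4}$.*

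*If $\lambda$ stays in a compact subset of $\mathbb R\setminus\{0\}$, then $\eta\xi(p)\asymp1$, and a given unit ball meets a path of the minority color of diameter $R$ with probability at most $Ce^{-cR}$.*

We also use the RSW, FKG and BK inequalities freely (see [19]).

2.3. *The critical scaling limit.* A *polygon* is a simply connected domain with an even number of marked prime ends, called *legs*. The boundary arcs between the legs are alternately black and white. Quadrilaterals and hexagons are polygons with four and six legs. The interfaces that start from the legs pair them, and this pairing is the *link pattern*.

We use the scaling limit at $p=1/2$ in the following standard form [5, 14, 21, 23]. It is local and conformally invariant: a conformal map between open subsets of polygons or cylinders preserves the law of the interfaces in these subsets. The interface from a leg is an $SLE_6$ until it swallows another leg. The link pattern of a quadrilateral obeys Cardy's formula.

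The Markov property passes to the limit as well. An *exploration* toward a point $x$ reveals the configuration outside a disc, or follows interfaces up to stopping times, and leaves a fixed neighborhood of $x$ untouched. The unexplored component of $x$ is then a polygon carrying a fresh percolation, and it is the limit in law of its discrete version. For example, reveal everything outside $B(x,R)$, and follow each entering interface until it exits or hits $B(x,r)$. We call the resulting polygon a *window*. It has at least $k$ legs with probability $\pi_k(r,R)$.

In a polygon $D$, we denote by $D^r$ the polygon obtained by following the interfaces from the legs until they end or hit $B(x,r)$.

PROPOSITION 2 ([14], Section 3). *Consider discrete approximations of two quadrilaterals containing $x$, and condition each on the event that $D^r$ has four legs. These legs are well separated with probability bounded from below. The two polygons $D^r$ can be coupled so as to coincide, up to an exchange of colors, with probability tending to $1$ as $\eta\to0$ and then $r\to0$.*

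Finally, let $\gamma$ be a winding loop. Its *conformal height* seen from the bottom is the number $y(\gamma)$ such that the region below $\gamma$ is mapped conformally onto $\{\operatorname{Im}\zeta<y(\gamma)\}$ by a map $\zeta+o(1)$ at $-i\infty$. By [20], when winding loops are discovered from above, the decrements of $y$ are i.i.d. with mean $\sqrt3$. Hence the mean number of critical winding loops per unit height tends to

$$W_0=1/\sqrt3.$$

2.4. *Derivatives in $p$.* The next bound will justify all passages to the limit in (2).

LEMMA 3. *Let $\lambda$ be bounded, and let $S$ be a set of $n+1\ge2$ cells of the cylinder. Take a minimal spanning tree of $S$, and let $\ell$ be the length of its longest edge. For $F=K$ or $N$,*

$$|\mathbb E_p\nabla_SF|\le C^n\eta^{5(n+1)/4}\,(\ell\wedge1)^{-5/4}\prod_{\text{edges }e}(|e|\wedge1)^{-5/4}e^{-c|e|}.\tag{4}$$

*For $F=N$, the factor $(\ell\wedge1)^{-5/4}$ can be omitted. If $\lambda$ is also bounded away from $0$, then* (4) *holds in the plane, with constants depending on $n$.*

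PROOF. Suppose that an annulus surrounds $I\subseteq S$, leaves $S\setminus I$ outside, and is crossed by fewer than four interface arcs. Then $F$ is the sum of a function of the colors in $I$ and a function of the colors in $S\setminus I$. Hence $\nabla_SF=0$ if $I\neq S$. For $F=N$, the first function is constant, so this also holds for $I=S$. Similarly, $\nabla_SF=0$ if a monochromatic circuit separates $S$.

Insert the edges of the tree in increasing order of length. Each component $I\ne S$ is created at a length $b_I$ and absorbed at the length $d_I=\operatorname{dist}(I,S\setminus I)$, where $b_I=\eta$ for singletons. Around a point of $I$, draw the annulus of radii $2\operatorname{diam}I+2\eta$ and $(d_I\wedge1)/4$, when it is not empty. These annuli are disjoint. The one around $I$ is crossed four times with probability at most

$$C\Big(R_I\,\frac{b_I\wedge1}{d_I\wedge1}\Big)^{5/4},\qquad R_I=\frac{\operatorname{diam}I\wedge d_I}{b_I},$$

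with $R_I=1$ for singletons. The product over $I$ telescopes to the powers in (4), apart from the factors $R_I$. The edges of length at most $r$ form at most $\sum_{|e|\le r}|e|/r$ components of diameter larger than $r$. Therefore,

$$\sum_I\log R_I\le\int_0^\infty\sum_{|e|\le r}|e|\,\frac{dr}{r^2}=n.$$

For $F=N$, we also use the annulus around $S$.

Each horizontal band of height one contains a monochromatic circuit with probability bounded from below. We use the bands that separate $S$ and avoid the annuli. Since $\sum|e|$ exceeds the height of $S$ by at most $n$, they give the exponential factor. In the plane, for large $\ell$, we use instead an annulus of width $c_n\ell$ that separates $S$ and stays at distance one from it. □

There are $(n+1)^{n-1}$ trees on $n+1$ labeled points, and $\frac54+\frac5{4n}<2$ for $n\ge2$. Summing (4) thus gives

$$\big|\partial_\lambda^n\big(\eta^{-5/4}\,\mathbb E_p\nabla_0F\big)\big|\le C^nn!\qquad(n\ge2)\tag{5}$$

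on the cylinder. In the plane, these derivatives are bounded on compact subsets of $\{\lambda\ne0\}$.

**3. Correlations of pivotal points.** In Sections 3 and 4, percolation is critical.

3.1. *One point in a polygon.* We start with an elementary identity. Give *charges* $q_a$ to points $v_a$, and let $\Pi=\prod_{a<b}(v_a-v_b)^{q_aq_b/3}$. If $q_0\in\{1,-3/2\}$, then differentiation gives

$$\frac3{2q_0^2}\,\partial_0^2\Pi=\sum_{b\ne0}\Big[\frac{\partial_b}{v_0-v_b}+\frac{q_b(q_b-1)}{6(v_0-v_b)^2}\Big]\Pi.\tag{6}$$

If the charges add up to $1$, then $\Pi$ is Möbius covariant, with exponent $q_b(q_b-1)/6$ at $v_b$. For $q_0=1$, (6) is the equation of a local martingale of $SLE_6$ started from $v_0$.

For the upper half-plane with legs $y_1<\dots<y_4$, define

$$\varepsilon(x)=c_1\frac{(\operatorname{Im}x)^{3/4}}{\prod_a|x-y_a|}\prod_{a<b}(y_b-y_a)^{1/3},\qquad T(x)=\frac{\pm c_2}{\prod_a(x-y_a)}\prod_{a<b}(y_b-y_a)^{1/3}.\tag{7}$$

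The constant $c_1>0$ will be fixed in Lemma 4. The constant $\pm c_2$ is chosen so that $T(x)=\sum_a(x-y_a)^{-1}\partial_{y_a}\mathcal C$, where $\mathcal C$ is the probability of a black crossing. This is possible by Cardy's formula, and the sign is given by the color of the arc through infinity.

In (7), the legs have charge $1$. The points $x$ and $\bar x$ have charge $-3/2$ in $\varepsilon$, and $x$ has charge $-3$ in $T$. We extend $\varepsilon$ and $T$ to all quadrilaterals by conformal covariance, with the factors $|f'(x)|^{2h}$ and $f'(x)^2$. Let $O$ stand for $\varepsilon$ or $T$, and let $\Delta=5/4$ or $2$ accordingly. By Koebe's theorem, $|O(x;D)|\le Cd^{-\Delta}$, where $d=\operatorname{dist}(x,\partial D)$.

Now let $D$ be any polygon. A *pattern* $\beta$ at $x$ is a noncrossing way to join four legs to $x$ and to pair the other legs. Coloring $x$ black or white turns it into a link pattern. Let $r_*$ be the first of the radii $r=d/2,d/4,\dots$ at which $D^r$ has at most four legs. Then

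$$\mathbb P(r_*\le r)\le C(r/d)^{35/12}.\tag{8}$$

If $D^{r_*}$ has four legs, then joining them to $x$ induces a pattern in $D$. We set

$$O_\beta(x;D)=\mathbb E\big[O(x;D^{r_*});\ D^{r_*}\text{ has four legs and induces }\beta\big].$$

By (8), $\sum_\beta|O_\beta(x;D)|\le Cd^{-\Delta}$, whatever the number of legs.

To interpret $T$, we use Schiffer's variation ([1], Chapter 7). For a small $\sigma\in\mathbb C$, let $\rho=2|\sigma|^{1/2}$. We change the conformal structure in $B(x,\rho)$ by taking as a chart the map equal to $\zeta+\sigma/(x-\zeta)$ outside this disc and affine inside it. Let $\mathbb E^\sigma$ refer to percolation on the new surface. Away from $x$, this surface is uniformized by

$$\zeta+\frac\sigma{x-\zeta}+\frac{\bar\sigma}{\bar x-\zeta}+O(\rho^3)\qquad\text{or}\qquad\zeta+\sigma\,\mathsf c(x-\zeta)+O(\rho^3),\tag{9}$$

for the half-plane and the cylinder, respectively. Under a change of coordinates $f$, the parameter $\sigma$ becomes $\sigma f'(x)^2$, with the same precision.

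LEMMA 4. *For a suitable $c_1$, the following hold in every polygon $D$.*

(a) *In discrete approximations of $D$, the probability that the cell at $x$ is pivotal for the link pattern, with pattern $\beta$, is $\frac{\sqrt3}2\eta^{5/4}(\varepsilon_\beta(x;D)+o(1))$.*

(b) *If $F$ is a function of the link pattern and $|F|\le1$, then*

$$\mathbb E^\sigma F-\mathbb EF=\sum_\beta\nabla_xF(\beta)\big(\sigma T_\beta+\bar\sigma\overline{T_\beta}\big)+O\big((\rho/d)^{35/12}\big).$$

(c) *If an exploration toward $x$ leaves the polygon $D'$, then $O_\beta(x;D)=\mathbb E\sum_{\beta'}O_{\beta'}(x;D')$, the sum being over the patterns $\beta'$ that induce $\beta$. The functions $O_\beta$ are conformally covariant.*

PROOF. (a) First let $D$ be a quadrilateral, and let $p_\eta(D)$ be the probability in question. We have $p_\eta(D)=\mathbb E[p_\eta(D^r);\text{four legs}]$. In the limit, $\varepsilon$ satisfies the same identity. Indeed, it is a local martingale by (6), it is bounded by $Cr^{-5/4}$ during the exploration, and it vanishes when legs merge.

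Given four legs, the variables $p_\eta(D^r)$ and $\varepsilon(x;D^r)$ are bounded by a constant times their means, by the separation in Proposition 2. The coupling in that proposition then shows that $p_\eta(D)/\varepsilon(x;D)\sim c_\eta$, where $c_\eta\asymp\eta^{5/4}$ does not depend on $D$.

For a general polygon, we condition on $D^{r_*}$. By (8) and dominated convergence, the probability is $c_\eta(\varepsilon_\beta+o(1))$. Applied in a window, this shows that $c_\eta$ is asymptotic to a constant times the four-arm probability, hence to a constant times $\eta^{5/4}$.

(b) In a quadrilateral, the formula holds with an error $O((\rho/d)^3)$, by (9) and the definition of $T$. In general, the exploration has the same law under both measures until it reaches the radius $4\rho$. If $r_*\ge4\rho$, we apply the quadrilateral case in $D^{r_*}$. The errors, and the contribution of $\{r_*<4\rho\}$, are $O((\rho/d)^{35/12})$ by (8).

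(c) For $\varepsilon$, the identity follows from (a) and the discrete Markov property. For $T$, it follows from (b) when $D$ is a quadrilateral.

For a general $D$, let $T^r_\beta$ be the right-hand side when $D'$ is the window of radii $r$ and $2r$. Conditioning on $D^{r_*}$ and using the quadrilateral case, we get $T_\beta^r=T_\beta+O(r^{35/12-2})$. For small $r$, the functions $T^r_\beta$ satisfy the required identity by the Markov property. Hence so do their limits. Covariance follows by applying the identity to the conformal image of the exploration that defines $O_\beta$. □

3.2. *Hexagons.* Number the legs of a hexagon counterclockwise. There are six patterns: in the $k$th one, the legs $k$ and $k+1$ are paired. Give it a coefficient $\omega_k\in\mathbb C$, and write $O_\omega=\sum_k\omega_kO_k$. We say that $\omega$ is *half-closed* if

$$\sum_{k=1}^6j^k\omega_k=0.\tag{10}$$

If $\omega=\nabla_xF$, then $\omega_k+\omega_{k+3}$ does not depend on $k$. It is the change in $F$ between the link pattern that connects the three white arcs and the one that connects the three black arcs. In that case, both $\omega$ and $\bar\omega$ satisfy (10). The next lemma shows that one of these two conditions is enough for holomorphicity.

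LEMMA 5. *Let $D$ be the upper half-plane with six legs $y_a$, and let $\omega$ be half-closed. Then $T_\omega$ is holomorphic in $x$, and $\varepsilon_\omega$ is a smooth solution of*

$$\frac23\bar\partial_x^2\varepsilon_\omega=\Big[\sum_a\frac{\partial_{y_a}}{\bar x-y_a}+\frac{\partial_x}{\bar x-x}+\frac h{(\bar x-x)^2}\Big]\varepsilon_\omega.\tag{11}$$

*The same holds for $T$ and $\varepsilon$ in a quadrilateral.*

PROOF. The last statement follows from (6) and (7). For hexagons, we give an explicit formula.

**1st step: candidates.** Let $O^{(6)}$ be the expression (7) written with six legs. Set

$$\Phi_k=\frac{O^{(6)}}{B(\frac13,\frac13)}\int_x^{y_k}(t-x)(t-x')\prod_a(t-y_a)^{-2/3}\,dt,$$

where $x'=\bar x$ for $\varepsilon$ and $x'=x$ for $T$. We choose the branch of the product that is positive on the arc $(y_{k-1},y_k)$. It has phase $j$ on $(y_k,y_{k+1})$.

The point $t$ has charge $-2$. The total charge is thus $1$, so $\Phi_k$ is covariant. The term of (6) that comes from $t$ is the derivative $\partial_t(\Pi/(v_0-t))$. It gives no boundary term at $t=x$, provided that $v_0\ne x$. It gives none at $y_k$ either, since up to a constant factor the path can be replaced by a loop around $y_k$ based at $x$. Hence $\Phi_k$ is a local martingale for the interface from each leg. It satisfies (11) if $O=\varepsilon$, and it is clearly holomorphic if $O=T$.

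Let two neighboring legs merge, the others staying apart. Since $\int_0^\infty(t(1+t))^{-2/3}dt=B(\frac13,\frac13)$, the limit of $\Phi_k$ is a multiple of the function $O$ of the remaining quadrilateral. The multiple is $1$ if $y_k,y_{k+1}$ merge, $-j$ if $y_{k-1},y_k$ merge, and $0$ otherwise. By RSW, $O_\omega$ has the same limits when $\omega_k=1$, $\omega_{k-1}=-j$ and the other coefficients vanish. These six vectors span the solutions of (10). It is therefore enough to prove that $U=O_\omega-\Phi_k$ vanishes for such an $\omega$.

**2nd step: uniqueness.** We work in the unit disc, with $x=0$ and $y_a=e^{i\theta_a}$. Let $\delta_1\le\dots\le\delta_5$ be the distances from $y_k$ to the other legs. Then $|O^{(6)}|\le C\prod_l\delta_l^{l/3}$, and the integral along the radius is $O(\delta_1^{-1/3}\prod_{l\ge2}\delta_l^{-2/3})$. Hence $U$ is bounded.

By Lemma 4(c), $U$ is a local martingale for each of the six radial $SLE_6$ curves. It is thus a weak solution of

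$$\Big[3\partial_{\theta_a}^2+\sum_{b\ne a}\cot\frac{\theta_b-\theta_a}2\,\partial_{\theta_b}+\Delta\Big]U=0$$

for each $a$. The sum of these equations is $\mathcal LU=-6\Delta U$, where

$$\mathcal L=3\psi^{-2}\operatorname{div}(\psi^2\operatorname{grad}),\qquad\psi=\prod_{a<b}\Big|\sin\frac{\theta_b-\theta_a}2\Big|^{1/3}.$$

In particular, $U$ is smooth. A direct computation gives $\mathcal L\psi=-\frac{35}2\psi$. As $\psi>0$, this implies that $3\int|\operatorname{grad}g|^2\psi^2\ge\frac{35}2\int g^2\psi^2$ for all compactly supported $g$.

We may assume that $U$ is real. For $\epsilon>0$, the support of $U_\epsilon=(U-\epsilon)_+$ meets the boundary only where at least two gaps between legs vanish. This set has codimension two, so it can be removed by cutoffs $\chi\to1$ with $\int|\operatorname{grad}\chi|^2\to0$. Taking $g=\chi U_\epsilon$ and integrating by parts, we obtain in the limit

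$$\frac{35}2\int U_\epsilon^2\,\psi^2\le6\Delta\int UU_\epsilon\,\psi^2.$$

Since $6\Delta\le12$, letting $\epsilon\to0$ shows that $U\le0$. The same argument applies to $-U$. □

3.3. *Ward identities.* Consider distinct points $v_1,\dots,v_k$ of the cylinder or of a polygon, and windows $D_a$ in small disjoint discs around them. Choose a pattern $\beta_a$ in each window, and keep the interfaces outside. This gives a *diagram*. It consists of a graph in which the points $v_a$ have degree four, and of other curves, called *spectators*. A *lobe* is an edge joining two consecutive edge-ends of the same vertex. It is *empty* if it bounds a disc that contains no other edge.

DEFINITION 6. A *weight* is a complex function $\omega$ of the diagram that vanishes when there is an empty lobe. It must be unchanged by isotopies, and by the addition of spectator loops, inside the small discs in which we place windows. We also require all moments of $\max_\beta|\omega|$ to stay bounded as the windows shrink. For $O^a\in\{\varepsilon,T,\bar T\}$, we set

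$$\Big\langle\prod_aO^a(v_a)\Big\rangle_\omega=\mathbb E\sum_{\beta_1,\dots,\beta_k}\omega\prod_aO^a_{\beta_a}(v_a;D_a).$$

The weight is *half-closed at $v_a$* if (10) holds whenever $D_a$ is a hexagon, the rest of the diagram being fixed.

By Lemma 4(c), these correlation functions do not depend on the windows. Indeed, a pattern in a smaller window either induces a pattern in a larger one, or creates an empty lobe.

If $x$ is a new vertex, we define $\nabla_x\omega$ by coloring $x$ black and then white. This weight and its conjugate are half-closed at $x$. It is also half-closed wherever $\omega$ is.

For a linear combination $F$ of $K$ and $N$ and for $|S|\ge2$, $\nabla_SF$ is a weight. Lemma 4(a), applied in each window, gives

$$G_F(S):=\Big\langle\prod_{x\in S}\varepsilon(x)\Big\rangle_{\nabla_SF}=\lim_{\eta\to0}\Big(\frac2{\sqrt3}\,\eta^{-5/4}\Big)^{|S|}\,\mathbb E_{1/2}\nabla_SF.\tag{12}$$

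We set $G_F(S)=0$ if $|S|=1$, in agreement with color symmetry.

On the cylinder, normalize the uniformizing map $f$ in (9) so that $f(\zeta)-\zeta$ has opposite limits at the two ends. A weight is *invariant* if transporting it by these maps does not change its correlation functions. This is automatic if it depends only on the topology of the diagram.

For a correlation function $G$, let $h_v=h$, $2$ or $0$ according to whether $v$ carries $\varepsilon$, $T$ or $\bar T$. Write

$$\mathcal W_\zeta G=\sum_{v\ne\zeta}\big[\mathsf c(\zeta-v)\partial_v-h_v\,\mathsf c'(\zeta-v)\big]G.$$

PROPOSITION 7. *Let $\omega$ be an invariant weight on the cylinder. The following hold in the sense of distributions, the dots standing for any other insertions.*

(i) $\langle T(\zeta)\cdots\rangle_{\nabla_\zeta\omega}=\mathcal W_\zeta\langle\cdots\rangle_\omega$.

(ii) *If $\omega$ is half-closed at $z$, then $\langle T(z)\cdots\rangle_\omega$ is holomorphic in $z$.*

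(iii) *In that case, $\langle T(z)\varepsilon(x)\cdots\rangle_{\nabla_x\omega}$ has, at $z=x$, the polar part*

$$\Big[\frac h{(z-x)^2}+\frac{\partial_x}{z-x}\Big]\langle\varepsilon(x)\cdots\rangle_\omega,$$

*where $x$ takes the place of $z$ in $\omega$.*

(iv) *If $\bar\omega$ is half-closed at $x$, then $G=\langle\varepsilon(x)\cdots\rangle_\omega$ satisfies*

$$\tfrac23\,\partial_x^2G=\tfrac13h\pi^2G+\mathcal W_xG.$$

PROOF. (i) Write $\langle\cdots\rangle_\omega=\mathbb E\Psi$ as in Definition 6, and perform a Schiffer variation at $\zeta$. The variable $\Psi$ depends on a small window around $\zeta$ only through its link pattern. By Lemma 4(b), the coefficient of $\sigma$ in $\mathbb E^\sigma\Psi$ is the left-hand side. By conformal covariance and (9), it is also the right-hand side.

The same argument applies in the half-plane with legs $y_a$. It gives

$$\langle T(\zeta)\varepsilon(x)\rangle_{\nabla_\zeta\omega}=\Big[\frac h{(\zeta-x)^2}+\frac{\partial_x}{\zeta-x}+\frac h{(\zeta-\bar x)^2}+\frac{\bar\partial_x}{\zeta-\bar x}+\sum_a\frac{\partial_{y_a}}{\zeta-y_a}\Big]\varepsilon_\omega.$$

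Suppose that there are four legs, or that there are six and $\bar\omega$ is half-closed. The conjugate of (11) then yields

$$\langle T(\zeta)\varepsilon(x)\rangle_{\nabla_\zeta\omega}=\frac{h\,\varepsilon_\omega}{(\zeta-x)^2}+\frac{\partial\varepsilon_\omega}{\zeta-x}+\frac23\partial^2\varepsilon_\omega+O(\zeta-x).\tag{13}$$

For $h=5/8$, a Taylor expansion shows that the form of (13) is preserved by conformal maps. So (13) holds in all such polygons.

(ii) Take a window of inner radius $r$ and fixed outer radius around a point $z_*$, and let $z\in B(z_*,r/2)$. By Lemma 5, the windows with at most six legs contribute a holomorphic function. The others have probability $O(r^{21/4})$, so they contribute $O(r^5\cdot r^{-2})$ by Hölder's inequality. Testing $\bar\partial_z$ against a mollifier of scale $r$ therefore gives $O(r^2)$. We let $r\to0$.

(iii) and (iv) We now have $\varepsilon$ at $x$ and $T$ at a nearby point, which we call $\zeta$ in both cases. By (ii), the correlation function has a Laurent expansion $\sum_ka_k(x)(\zeta-x)^k$. Take a window of inner radius $r$ around a point $x_*$. Compute $a_k$ on the circle $|\zeta-x_*|=r/2$, and average it against a mollifier supported in $B(x_*,r/4)$. Inside the window, the two insertions are $O(r^{-13/4})$ times the weight.

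In case (iii), the windows with six legs or more contribute $O(r^{5/2-13/4-k})$ to $a_k$, because $35/12>5/2$. They contribute the same order to its claimed value. This tends to $0$ for $k\le-1$. In a quadrilateral, $\omega$ is a multiple of $\nabla_\zeta F$, where $F$ is the crossing indicator. Since $\nabla_x\nabla_\zeta F=\nabla_\zeta\nabla_xF$, (13) gives the claimed polar part. Windows with fewer legs contribute nothing.

In case (iv), we use the weight $\nabla_\zeta\omega$. Now (13) applies to all windows with at most six legs, and the others contribute $O(r^{5-13/4})$. Hence $a_0=\frac23\partial_x^2G$. On the other hand, $a_0=\frac13h\pi^2G+\mathcal W_xG$ by (i). □

**4. Two conservation laws.** A holomorphic function on the cylinder that vanishes at both ends has residues adding up to zero. For the weights $\nabla_SF$, this only expresses translation invariance. We now construct weights for which it says more.

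4.1. *Two half-closed weights.* Consider a diagram with two vertices $z$ and $w$, and fix lifts of these points to $\mathbb C$. An edge between them has *shift* $\tau\in\mathbb Z$ if its lift from $z$ ends at $w-\tau$. Turning counterclockwise around $z$ from one such edge to the next, the shift increases by $1$ if the region between them contains the top. It decreases by $1$ if this region contains the bottom.

Suppose that the graph is connected and has no empty lobe. It is then of one of the following types, and we attach a number $\tau$ to it.

- $R$: four edges from $z$ to $w$, all of shift $\tau$.
- $B^\pm$: three edges of shift $\tau$, and one of shift $\tau\pm1$.
- $S$: two edges of shift $\tau-\frac12$, and two of shift $\tau+\frac12$.
- $C$: two edges of mean shift $\tau$, and a lobe at each vertex. One lobe surrounds the top and the other the bottom.

Let $F_s=K+sN$. Counting loops in the four colorings of $z$ and $w$, we find that $\nabla_z\nabla_wF_s$ equals $2$ for the types $R$ and $B^\pm$, $2s$ for $S$, and $2(1-s)$ for $C$. It vanishes on all other diagrams.

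We also need a height. Choose $Y$ so that all windows lie in $\{|\operatorname{Im}\zeta|<Y\}$. Let $\gamma_-$ be the highest winding loop below this band, and $\gamma_+$ the lowest one above it. Between them, let $n_-$ and $n_+$ be the numbers of winding spectators below and above the graph. Set

$$H=\tfrac12(n_--n_+)+\tfrac12W_0\big(y(\gamma_-)+y(\gamma_+)\big),$$

where $y(\gamma_+)$ is the conformal height seen from the top. With $\mu=i\sqrt3/2$, we define

$$\Omega_s=(\tau-\mu sH)\,\nabla_z\nabla_wF_s+\frac s2\big(\mathbf 1_{B^+}-\mathbf 1_{B^-}\big).\tag{14}$$

Fix a vertical strip that avoids the windows. Every winding spectator, and every full turn of an edge, crosses this strip between $\gamma_-$ and $\gamma_+$. By RSW and BK, the moments of $\max|\Omega_s|$ therefore grow at most polynomially in $Y$, uniformly in the windows.

By Wald's identity and the definition of $W_0$, correlation functions do not change if $\gamma_\pm$ are replaced by farther loops, chosen by stopping rules. In particular, they do not depend on $Y$. The maps (9) preserve $y(\gamma_-)+y(\gamma_+)$, thanks to our normalization. Hence $\Omega_s$ and its derivatives $\nabla_{x_1}\cdots\nabla_{x_n}\Omega_s$ are invariant weights.

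LEMMA 8. *If $s\in\{1,-2\}$, then $\Omega_s$ is half-closed at $z$, and $\overline{\Omega_s}$ is half-closed at $w$.*

PROOF. Exchanging $z$ and $w$ reverses the shifts and turns $\Omega_s$ into $-\overline{\Omega_s}$. It is thus enough to consider a hexagon around $z$. Put $g_k=(\omega_k+\omega_{k+3})/2$. Then (10) reads

$$g_2=\tfrac12(g_1+g_3)+\mu(g_1-g_3).\tag{15}$$

If $w$ has an empty lobe, or is not connected to the hexagon, then all the $\omega_k$ vanish. Suppose next that the legs $k$ and $k+1$ are joined outside the hexagon by an arc that does not wind around the cylinder. Then the patterns $k-1,k,k+1$ have the same type, the same $\tau$ and the same $H$, while the three other patterns have an empty lobe. So (10) holds.

In the remaining cases, two consecutive legs are joined around exactly one end. A rotation by $\pi$ exchanges the ends and changes the sign of $\Omega_s$, so we may assume that it is the bottom. After renumbering the legs, there are two possibilities.

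*Four legs go to $w$.* The legs $1,\dots,4$ go to $w$, and the legs $5,6$ are joined around the bottom. Pattern $4$ lowers the shift of the fourth edge by $1$. Pattern $6$ raises the shift of the first edge by $1$. Pattern $5$ creates a winding spectator below the graph, so it raises $H$ by $\frac12$. For $k\le3$, pattern $k$ is of type $C$ if the top lies between the edges $k$ and $k+1$, and it has an empty lobe otherwise.

There are four positions for the top. In the table, we subtract a common integer $\tau$ from the shifts, and $Z=\tau-\mu sH$ from the $g_k$.

| Top between edges | Shifts | Types of patterns $4,5,6$ | $g_1$ | $g_2$ | $g_3$ |
|---|---|---|---|---|---|
| 4 and 1 | $0,0,0,0$ | $B^-,R,B^+$ | $-\frac s4$ | $-\frac{\mu s}2$ | $\frac s4$ |
| 1 and 2 | $-1,0,0,0$ | $S,B^-,R$ | $-\frac s2$ | $-\frac s4-\frac{\mu s}2$ | $0$ |
| 2 and 3 | $0,0,1,1$ | $B^+,S,B^-$ | $\frac s4$ | $\frac12-\frac{\mu s^2}2$ | $1-\frac s4$ |
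| 3 and 4 | $0,0,0,1$ | $R,B^+,S$ | $0$ | $\frac s4-\frac{\mu s}2$ | $\frac s2$ |

Three of these rows satisfy (15) for every $s$. The third row satisfies it exactly when $s^2+s=2$.

*Two legs go to $w$.* The legs $1,2$ go to $w$, whose lobe surrounds the top. The arcs $(4,5)$ and $(3,6)$ are nested around the bottom. The patterns $1,3,5$ have weight zero. The patterns $2,4,6$ are of type $C$. On whichever side of the two edges the lobe of $w$ lies, their mean shifts are of the form $\tau$, $\tau+\frac12$, $\tau+1$. Pattern $4$ also raises $H$ by $\frac12$. Hence

$$(g_1,g_2,g_3)=(1-s)\big(Z+\tfrac12-\tfrac12\mu s,\ Z,\ Z+1\big).$$

Since $\mu^2=-3/4$, this satisfies (15) for $s=1$ and for $s=-2$. □

4.2. *The sum of the residues.* Fix $s\in\{1,-2\}$ and $n\ge1$, and write $F=F_s$. Let $X$ be the set of $n$-tuples $x=(x_1,\dots,x_n)$ of distinct points of the cylinder, all different from $x_0=0$. Let $d_a$ be the distance from $x_a$ to the nearest other point, truncated at $1$. We consider on $X$ the system

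$$\frac23\partial_b^2g=\frac{h\pi^2}3g+\sum_{\substack{0\le a\le n\\a\ne b}}\big[\mathsf c(x_b-x_a)\partial_a-h\,\mathsf c'(x_b-x_a)\big]g\qquad(1\le b\le n),\tag{16}$$

in which $\partial_0$ stands for $-\partial_1-\dots-\partial_n$.

PROPOSITION 9. *There are functions $V_1,\dots,V_n$ on $X$ with the following properties.*

(a) *We have*

$$\sum_{a=1}^n\partial_aV_a=\Big(\frac{3n-5}8+\frac{\sqrt3\,s}4W_0\Big)G_F(0,x).$$

(b) *The functions $V_a$, $G_F(0,x)$ and $G_N(0,x)$ are bounded by $C(1+\max_b|\operatorname{Im}x_b|)^C\prod_{b=0}^nd_b^{-5/4}$. Their complex conjugates solve* (16).

(c) *Translate the points indexed by a nonempty set $J\subseteq\{1,\dots,n\}$ to $\pm i\infty$. Then $G_F(0,x)$ and $G_N(0,x)$ tend to $0$, and, locally uniformly,*

$$V_a\longrightarrow\mp\frac{\mu s}2\,\mathbf 1_{a\in J}\,G_N(x_J)\,G_F(0,x_{J^c}).$$

PROOF. For the moment, let $x_0=w$ vary. Write $G=G_F(w,x)$ and $\nabla_x=\nabla_{x_1}\cdots\nabla_{x_n}$. Consider

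$$\mathcal T(z)=\Big\langle T(z)\prod_{a=0}^n\varepsilon(x_a)\Big\rangle_{\nabla_x\Omega_s}+(z-w)\Big\langle T(z)\prod_{a=0}^n\varepsilon(x_a)\Big\rangle_{\nabla_x\nabla_z\nabla_wF}.$$

This function does not depend on the lifts of $z$ and $w$, because $\tau+z-w$ does not. By Lemma 8 and Proposition 7(ii), it is holomorphic away from the points $x_a$. It tends to $0$ at both ends, since the weights vanish when a winding loop separates $z$ from the other points. By Proposition 7(i), its second term is $(z-w)\mathcal W_zG$.

We first determine the pole at $w$. The first term of $\mathcal T$ is $O(|z-w|^{-13/4})$, so its polar part is $\sum_{k=1}^3A_k(z-w)^{-k}$. By Lemma 8, Proposition 7(iv) applies at $w$. Comparing the coefficients of $(z-w)^{-5}$ in that equation gives $8A_3=5A_3$, so $A_3=0$. The coefficients of $(z-w)^{-3}$ then give

$$\tfrac43A_1+\tfrac83\partial_wA_2=3A_1,$$

that is, $A_1=\partial_wA_2/h$.

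Let $hG_a$ be the coefficient of $(z-x_a)^{-2}$ in $\mathcal T$. We have just shown that the residue of $\mathcal T$ at $w$ is $\partial_wG_0+hG$. By Proposition 7(iii), its residue at $x_a$ is $\partial_aG_a+(h-1)G$ for $a\ge1$. The residues add up to zero, so

$$\partial_wG_0+\sum_{a\ge1}\partial_aG_a=\frac{3n-5}8\,G.$$

Translating all the points by $t$ adds $W_0\operatorname{Im}t$ to $H$. It therefore adds $-\mu sW_0(\operatorname{Im}t)\,G$ to each $G_a$. It follows that

$$\partial_wG_0+\sum_{a\ge1}\partial_aG_0=-\frac{\sqrt3\,s}4W_0G.$$

The functions $V_a=G_a-G_0$ are thus translation invariant, and they satisfy (a).

The bound in (b) follows from Definition 6, with windows of size comparable to $d_b$, and from Cauchy's formula on the circle of radius $d_a/3$ around $x_a$. For $b\ge1$, Proposition 7(iv) applies to $\overline{\mathcal T}$ at $x_b$. The point $z$ does not contribute to this equation, since $\overline{\mathcal T}$ is antiholomorphic in $z$ and $h_z=0$. The factor $\bar z-\bar w$ commutes with it. Taking Laurent coefficients, we get (16) for $\overline{V_a}$. The same proposition gives (16) for the real functions $G_F$ and $G_N$.

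For (c), note that with probability exponentially close to $1$, a winding loop separates $x_J$ from the other points. When $z$ stays near these other points, the colors of $x_J$ then affect $\Omega_s$ only through $H$, and $\nabla_{x_J}H=\mp\frac12\nabla_{x_J}N$. The two parts of the diagram become independent. Hence $G_a\to\pm\frac12\mu s\,G_N(x_J)G_F(w,x_{J^c})$ for $a\notin J$, including $a=0$. When $J^c$ is empty, we use here that $\langle T(z)\varepsilon(w)\rangle_{\nabla_z\nabla_wF}=0$, because exchanging the colors changes the sign of $T$.

For $a\in J$, we compute $G_a$ with $z$ near $x_a$. The weights then vanish on the same event, so $G_a\to0$. The weights that define $G_F$ and $G_N$ vanish on it too. □

**5. Differential equations.** We would like to integrate Proposition 9(a) over $X$. The integrals diverge when points collide. We will show that the divergent terms have noninteger exponents, so that they leave no finite boundary term.

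5.1. *Local expansions.* Through $x\mapsto e^{2i\pi x}$, the set $X$ is the moduli space of spheres with $n+3$ marked points. Let $\bar X$ be its Deligne–Mumford compactification. Near any point of $\bar X$, the boundary is given by $t_1\cdots t_m=0$ in suitable coordinates. It has two kinds of components.

- On a *collision divisor*, $k\ge2$ of the points $x_0,\dots,x_n$ merge, and $|t|$ measures their diameter. The volume element is of order $|t|^{2k-4}d^2t$.
- On an *end divisor*, a group $x_J$ goes to one end. The volume element is of order $|t|^{-2}d^2t$.

We call a function on $X$ *tame* if, near each point of $\bar X$, it is a finite sum of terms

$$A(t)\prod_{i\le m}|t_i|^{2e_i}(\log|t_i|)^{p_i},$$

with $A$ real-analytic and $p_i\in\mathbb N$. The numbers $e_i$, taken modulo $1$, are its *exponents* along the divisor $\{t_i=0\}$.

LEMMA 10. *The functions in Proposition* 9(b) *are tame. They have no integer exponent along the collision divisors with $k\le4$.*

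PROOF. **1st step: regular singularities.** The system (16) expresses every derivative in terms of the square-free ones. It therefore defines an algebraic vector bundle on $X$ with a flat connection. We use Deligne's criterion ([7], Théorème II.4.1). If the connection is regular at a generic point of each boundary divisor of $X$ in $(\mathbb P^1)^n$, then it is regular in every compactification. Near each point of $\bar X$, it then has a fundamental matrix $Y_0(t)\prod_it_i^{R_i}$, with $Y_0$ meromorphic and with commuting constant matrices $R_i$.

To check regularity along a divisor $\{v=0\}$, we need a finite generating family of derivatives whose span is stable under $\vartheta=v\partial_v$. Here spans, written $\langle\cdot\rangle$, have holomorphic coefficients and are taken modulo (16). When one point goes to an end, the square-free derivatives will do.

Next take $v=x_1-x_2$. Let $P=\partial_1+\partial_2$, and let $l,l'$ denote indices larger than $2$. The difference of the first two equations, their sum, and the other equations give, respectively,

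$$\vartheta P\in\langle1,P,\partial_l\rangle,\qquad\vartheta^2\in\langle1,\vartheta,P,P^2,\partial_l\rangle,\qquad\partial_l^2\in\langle1,\vartheta,P,\partial_{l'}\rangle.$$

Let $Q$ run over the square-free monomials in the $\partial_l$. By the last relation and induction on the degree, each $\partial_lQ$ lies in $\langle Q,\vartheta Q,PQ\rangle$. It follows that $\langle Q,\vartheta Q,PQ,P^2Q\rangle$ is stable under $\vartheta$.

For $v=x_1$, and with $l,l'\ge2$, we have similarly $\vartheta^2,\partial_l^2\in\langle1,\vartheta,\partial_{l'}\rangle$. So $\langle Q,\vartheta Q\rangle$ is stable.

**2nd step: tameness.** Let $g$ be one of our solutions of (16). Applying $\bar\partial_b^2$ to the $b$th equation and summing gives an elliptic equation. By interior estimates, the derivatives of $g$ grow at most polynomially in the $1/|t_i|$, as $g$ does.

The vector of its square-free derivatives is the fundamental matrix applied to an antiholomorphic vector. Since $g$ is single-valued, it can be written $Y_0(t)\prod_i|t_i|^{2R_i}\,\overline{f(t)}$, with $f$ holomorphic and single-valued. The growth bound shows that $f$ is meromorphic. Hence $g$ is tame, and its exponents are eigenvalues of the $R_i$.

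**3rd step: exponents.** Consider a collision of $k$ points. Choose one of them as a base point, taking $x_0$ if it is present. Let $v_1,\dots,v_{k-1}$ be the positions of the others relative to it. We work in the region $|v_1|\ll\dots\ll|v_{k-1}|\ll1$, near an intersection of $k-1$ divisors.

The local monodromies commute. So each exponent $e$ of our divisor is attained by a holomorphic solution that is an eigenvector for all of them. Take its leading term in $v_1$, then in $v_2$, and so on. This gives a monomial $\prod_bv_b^{a_b}$, with $e=\sum_ba_b$ modulo $1$. At leading order, the equation for the $b$th point reads

$$\tfrac23a_b(a_b-1)+a_b=h+\sum_{l<b}(a_l+h).$$

In terms of $\sigma_b=4a_b+1$, this means that $\sigma_1=\pm4$ and $\sigma_{b+1}=\pm(\sigma_b+3)$. The possible values of $4\sum_ba_b$ are therefore

$$\{3,-5\}\ \ (k=2),\qquad\{9,-5,-7\}\ \ (k=3),\qquad\{18,-2,-6,-10\}\ \ (k=4).$$

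None of them is divisible by $4$. □

5.2. *Finite parts.* Let $\varpi(x)=|q-1|^2/(1+|q|^2)$, where $q=e^{2i\pi x}$. On $\bar X$, the function $\varpi(x_a-x_b)$ is locally the product of a positive real-analytic function and of the $|t_i|^2$ for the collisions that involve both $x_a$ and $x_b$. For a family of complex numbers $\epsilon=(\epsilon_{ab})_{0\le a<b\le n}$, set

$$\varpi^\epsilon=\prod_{a<b}\varpi(x_a-x_b)^{\epsilon_{ab}}.$$

We say that a tame function $\Phi$ is *admissible* if it has the following two properties.

- It tends to $0$ at generic points of the end divisors.
- At generic points of each collision divisor, its terms with integer exponent are $o(|t|^{2-2k})$.

The first property forces every term of the expansion along an end divisor to have positive degree in $t$. So $\int_X\varpi^\epsilon\Phi$ converges when the real parts of the $\epsilon_{ab}$ are large. A partition of unity and Taylor's formula show that it extends meromorphically in $\epsilon$. A pole through $\epsilon=0$ could only come from a term $|t|^{-2}(\log|t|)^p\,d^2t$, and the second property excludes this.

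We denote the value at $\epsilon=0$ by $\mathrm{f.p.}\int\Phi$. It is the usual integral if $\Phi$ is integrable. For $F=K$, $N$ or $F_s$, we set $g_F^{(0)}=0$ and

$$g_F^{(n)}=\mathrm{f.p.}\int_XG_F(0,x)\qquad(n\ge1).$$

The integrand is admissible, by Lemma 10 for $k\le4$ and by Proposition 9(b) for $k\ge5$.

PROPOSITION 11. *For $s\in\{1,-2\}$, $F=F_s$ and $n\ge0$,*

$$\frac{3n-5}4\,g_F^{(n)}=-\frac{\sqrt3\,s}2\Big[W_0\,g_F^{(n)}+\sum_{k=1}^n\binom nkg_N^{(k-1)}g_F^{(n-k)}\Big].\tag{17}$$

PROOF. We may assume that $n\ge1$. We first remove the limits of $V_a$ at the ends. Let $\theta(y)=\frac12\tanh(2\pi y)$, so that $\theta(\operatorname{Im}x)$ is real-analytic on the sphere. Set $U_0=0$ and

$$U_a=V_a+\mu s\sum_{J\ni a}\theta(\operatorname{Im}x_{\min J})\,G_N(x_J)\,G_F(0,x_{J^c}).$$

When a group of points goes to an end, only the term in which $J$ is this group survives. By Proposition 9(c), $U_a$ then tends to $0$. Since $G_N$ is translation invariant, Proposition 9(a) gives

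$$\sum_a\partial_aU_a=\frac{3n-5}8G_F+\frac{\sqrt3\,s}4\Big[W_0G_F+\sum_{J\ne\varnothing}\theta'(\operatorname{Im}x_{\min J})\,G_N(x_J)\,G_F(0,x_{J^c})\Big].\tag{18}$$

The maps that forget points are locally monomial in the boundary coordinates, so the products $G_N(x_J)G_F(0,x_{J^c})$ are tame. Consider a collision of $k\le4$ points. If exactly one factor contains at least two of these points, then the exponent is not an integer, by Lemma 10. If each factor contains two of them, then the exponent is $\frac12$ modulo $1$. If each contains one, then the product is bounded. For $k\ge5$, all our functions are $O(|t|^{-5k/4})=o(|t|^{3-2k})$.

In every case, the terms of $U_a$ with integer exponent are $o(|t|^{3-2k})$. Hence the functions

$$\Phi_{ab}=(\partial\log\varpi)(x_a-x_b)\,(U_a-U_b)$$

are admissible, and so is each term on the right-hand side of (18). For large $\epsilon$, integration by parts gives

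$$\int_X\varpi^\epsilon\sum_a\partial_aU_a=-\sum_{a<b}\epsilon_{ab}\int_X\varpi^\epsilon\,\Phi_{ab}.$$

The continuation of the right-hand side vanishes at $\epsilon=0$. So the finite part of the integral of (18) is zero.

To compute the term indexed by $J$, we first set $\epsilon_{ab}=0$ for the pairs with exactly one index in $J$. The integral then factorizes. Since $\int\theta'=1$, its value at $\epsilon=0$ is $g_N^{(|J|-1)}g_F^{(n-|J|)}$. This proves (17). □

5.3. *Scaling functions.* We now return to $p=1/2+\lambda\eta^{3/4}$. Let $b_N=0$, and let $b_K=\sum_x\mathbb E_{1/2}\nabla_0\nabla_xK$, computed in the plane. This sum converges by Proposition 1, and it does not depend on $\eta$.

PROPOSITION 12. *On the cylinder of circumference $L$, and for $F=K$ or $N$, the limit*

$$\varphi_F(\lambda,L)=\lim_{\eta\to0}\frac2{\sqrt3}\,\eta^{-5/4}\big[\mathbb E_p\nabla_0F-b_F\,(p-\tfrac12)\big]$$

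*exists locally uniformly, and it is real-analytic. The mean number of winding loops per unit height converges to a function $W(\lambda,L)$, with $\partial_\lambda W=L\varphi_N$. For $s\in\{1,-2\}$, the function $\varphi_s=\varphi_K+s\varphi_N$ satisfies*

$$\partial_L\varphi_s=-\frac{\sqrt3\,s}2\,W\varphi_s.\tag{19}$$

PROOF. By rescaling the lattice, it is enough to treat $L=1$. We then have

$$\varphi_F(\lambda,L)=L^{-5/4}\varphi_F(\lambda L^{3/4},1),\qquad W(\lambda,L)=L^{-1}W(\lambda L^{3/4},1).\tag{20}$$

We claim that the $n$th derivative at $\lambda=0$ of the discrete quantity tends to $g_F^{(n)}$. For $n=0$, it vanishes by color symmetry. For $n\ge2$, and for $n=1$ and $F=N$, the claim follows from (2), (12) and Lemma 3, by dominated convergence.

Let $n=1$ and $F=K$, and take $|x|\le r=1/10$. The values of $\nabla_0\nabla_xK$ in the plane and on the cylinder agree, unless four interfaces go from distance $2|x|$ to distance $1/3$. Their expectations thus differ by $O(\eta^{5/2}|x|^{-5/4})$. Let $G^{\rm pl}$ be the limit (12) in the plane, which is homogeneous of degree $-5/2$. The derivative tends to

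$$\int_{|x|<r}(G_K-G^{\rm pl})+\int_{\mathbb C/\mathbb Z,\ |x|>r}G_K-\int_{\mathbb C,\ |x|>r}G^{\rm pl}.$$

By homogeneity, the last term, with its sign, is the value at $\epsilon=0$ of the continuation of $\int_{|x|<r}\varpi^\epsilon G^{\rm pl}$. So the limit is $g_K^{(1)}$, as claimed.

By (5), the discrete quantities extend analytically, with uniform bounds, to a complex neighborhood of any compact interval. They therefore converge for all real $\lambda$. Integrating in $\lambda$ gives $W(\lambda,1)=W_0+\int_0^\lambda\varphi_N$.

Finally, by (20), the two sides of (17) are the $n$th derivatives in $\lambda$ of the two sides of (19), at $\lambda=0$ and $L=1$. Hence (19) follows by analyticity and scaling. □

REMARK 13. For $n=1$ and $s=1$, (17) reads $g_{F_1}^{(1)}=\sqrt3\,W_0\,g_{F_1}^{(1)}$. This agrees with the value $W_0=1/\sqrt3$ taken from [20], and it provides a check on the signs and the constants in (14).

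**6. Winding clusters and the exponent $\alpha$.**

6.1. *The Painlevé equation.* The two equations (19) can be solved explicitly in terms of $W$, and scaling closes the system.

THEOREM 14 (Winding loops). *Problem* (1) *has a unique solution $u$. There is a constant $m_0>0$ such that, for all $\lambda\ne0$ and $L>0$, with $m=m_0|\lambda|^{4/3}$,*

$$W(\lambda,L)=-\frac{2m}{\sqrt3}\,u'(mL),\qquad\varphi_s(\lambda,L)=-\frac{8m^2}{3\sqrt3\,\lambda}\,e^{su(mL)}\quad(s=1,-2).$$

PROOF. Fix $\lambda\ne0$. Unless four interfaces go from the cell $0$ to distance $L/3$, we have $\nabla_0N=0$, and $\nabla_0K$ is the same on the cylinder and in the plane. By Proposition 1, the exceptional event has probability at most $C\eta^{5/4}e^{-cL}$. So $\varphi_N\to0$ as $L\to\infty$, and the following two limits exist and are equal:

$$\varphi_\infty(\lambda):=\lim_{L\to\infty}\varphi_K(\lambda,L)=\lim_{\eta\to0}\frac2{\sqrt3}\,\eta^{-5/4}\big[\Lambda'(p)-b_K(p-\tfrac12)\big].\tag{21}$$

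Proposition 1 also shows that $W$ decays exponentially in $L$. Let

$$v(L)=\frac{\sqrt3}2\int_L^\infty W(\lambda,L')\,dL'\ge0.$$

By (19), $\varphi_s=\varphi_\infty e^{sv}$. Subtracting the two cases gives $3\varphi_N=\varphi_\infty(e^v-e^{-2v})$. On the other hand, (20) implies that $\partial_L(LW)=\frac34\lambda\,\partial_\lambda W=\frac34\lambda L\varphi_N$. Hence

$$(Lv')'=M\,L\,\frac{e^v-e^{-2v}}3,\qquad M=-\frac{3\sqrt3}8\,\lambda\,\varphi_\infty(\lambda).\tag{22}$$

As $L$ goes from $0$ to $\infty$, $Lv'$ goes from $-\frac{\sqrt3}2W_0=-\frac12$ to $0$. Since $v\ge0$, (22) forces $M>0$. This is the step that excludes cancellations.

By scaling and color symmetry, $M=m_0^2|\lambda|^{8/3}$ for some $m_0>0$. Then $u(r)=v(r/m)$ solves (1), and the formulas follow.

It remains to prove uniqueness. The difference $g$ of two solutions satisfies $(rg')'=a(r)g$, with $a>0$. Suppose that $g$ is positive somewhere. As $g\to0$ at infinity, there is an $r_1$ with $g(r_1)>0$ and $g'(r_1)<0$. The equation then gives $rg'(r)\le r_1g'(r_1)<0$ for all $r<r_1$. This contradicts the condition at $0$. □

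6.2. *The correlation length.* We now identify $m$.

PROPOSITION 15. *As $p\to1/2$, we have $\xi(p)\sim m_0^{-1}|p-1/2|^{-4/3}$.*

PROOF. Take $\lambda=-1$, and let $m_\eta=1/(\eta\xi(p))$. We must show that $m_\eta\to m_0$. The function $u$ is positive, tends to $0$, and satisfies $u''+u'/r=(1+o(1))u$ at infinity. Hence $u'/u\to-1$, and Theorem 14 gives

$$W(-1,L)=e^{-m_0L+o(L)}.\tag{23}$$

For a site $v$, let $a(v)$ be the probability of a black path between the unit balls around $0$ and $v$. We glue such paths, with displacements alternately $v$ and $\bar v$, using RSW circuits and FKG. By the definition of $\xi$, this gives $a(v)\le Ce^{-m_\eta|\operatorname{Re}v|}$.

A black winding circuit that meets a given band of height one contains a path of horizontal extent $L-1$ starting from this band. Either this path stays within distance $L^2$ of the band, or an event of probability $O(e^{-cL^2})$ occurs. So the circuit exists with probability at most $CL^Ce^{-m_\eta L}$. By BK, the same bound holds for the mean number of winding loops per unit height. Comparing with (23), we get $\limsup m_\eta\le m_0$.

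Conversely, consider the regular hexagon of inradius $R$ whose sides are perpendicular to the lattice directions. Let $q_R$ be the probability of a black path from the central unit ball to its boundary. Cutting a long path at its successive exits from such hexagons and using BK, we find that $e^{-m_\eta(R+2)}\le CRq_R$.

By symmetry, there is thus a site $v$ with $|\operatorname{Re}v-R|\le1$ such that the unit balls around $0$ and $v$ are connected inside $B(0,3R)$ with probability at least $cR^{-2}e^{-m_\eta R}$. Gluing as before around the cylinder, we create a black winding circuit with probability at least

$$c_R\big(cR^{-2}e^{-m_\eta R}\big)^{L/(R-1)}.$$

A neighboring band of height $L$ contains a white circuit with probability bounded from below, and there is then a winding loop between the two circuits. Comparing with (23) and letting $R\to\infty$, we get $m_0\le\liminf m_\eta$. □

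Each black winding cluster is bounded by two winding loops. Theorem 14 and Proposition 15 therefore give the third result announced in the introduction.

6.3. *The free energy.* We can now state and prove the main result.

THEOREM 16 (Specific heat exponent). *Let $A=m_0^2/4>0$. As $\delta=p-1/2\to0$,*

$$\kappa(p)=\kappa(\tfrac12)-\frac\delta4+\frac{b_K}4\,\delta^2-(A+o(1))\,|\delta|^{8/3},$$

*and for every $k\ge3$,*

$$\kappa^{(k)}(p)\sim-A\,\frac{d^k}{d\delta^k}|\delta|^{8/3}.$$

*In particular, $\kappa$ is not three times differentiable at $1/2$, the exponent $\alpha$ exists and equals $-2/3$, and*

$$\lim_{p\to1/2}\,(p-\tfrac12)^3\,\kappa'''(p)\,\xi(p)^2=-\frac{20}{27}.\tag{24}$$

PROOF. By (21) and (22), for $\lambda\ne0$,

$$\eta^{-5/4}\big[\Lambda'(p)-b_K\delta\big]\longrightarrow-\tfrac43\,m_0^2\,|\lambda|^{5/3}\operatorname{sgn}\lambda.$$

By Lemma 3, the derivatives of order at least two of the left-hand side are bounded on compact subsets of $\{\lambda\ne0\}$. Hence all the derivatives converge as well. We take $\lambda=\pm1$ and $\eta=|\delta|^{4/3}$. This gives

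$$\Lambda'(p)=b_K\delta-\big(\tfrac43m_0^2+o(1)\big)|\delta|^{5/3}\operatorname{sgn}\delta,$$

together with the differentiated versions of this expansion. The statements about $\kappa$ follow by integration and from (3). Finally, $\frac83\cdot\frac53\cdot\frac23\cdot\frac14=\frac{20}{27}$, so (24) follows from Proposition 15. □

REMARK 17. Per unit area instead of per site, the constant in (24) becomes $-40/(27\sqrt3)$. Its absolute value is the square of the universal ratio $R_\xi^+$ predicted in [6, 22].

**7. Open questions.** The constant $m_0$ depends on the amplitude of the four-arm probability on the lattice, and our argument does not compute it. The function $u$ and the constant in Remark 17 should be the same for all planar models in this universality class. The lattice enters our proof only through color symmetry and the facts listed in Section 2.

We have only computed the mean number of winding loops. It would be interesting to find half-closed weights that give its higher moments, or the number of clusters crossing a strip.

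Finally, consider gradient percolation on a cylinder whose circumference is comparable to the width of the front found in [18]. Several fronts can then coexist. Our proof uses in an essential way that $\lambda$ is constant, and we do not know whether their mean number satisfies a differential equation like (1).

**REFERENCES**

[1] Ahlfors, L. V. (1973). *Conformal Invariants.* McGraw-Hill.

[2] Belavin, A. A., Polyakov, A. M. and Zamolodchikov, A. B. (1984). Infinite conformal symmetry in two-dimensional quantum field theory. *Nuclear Phys. B* **241**.

[3] Bernard, D. and LeClair, A. (1991). Quantum group symmetries and non-local currents in 2D QFT. *Comm. Math. Phys.* **142**.

[4] Camia, F. and Feng, Y. (2024). Conformally covariant probabilities, operator product expansions, and logarithmic correlations in two-dimensional critical percolation. Preprint.

[5] Camia, F. and Newman, C. M. (2006). Two-dimensional critical percolation: The full scaling limit. *Comm. Math. Phys.* **268**.

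[6] Delfino, G. and Cardy, J. L. (1998). Universal amplitude ratios in the two-dimensional $q$-state Potts model and percolation from quantum field theory. *Nuclear Phys. B* **519**.

[7] Deligne, P. (1970). *Équations différentielles à points singuliers réguliers.* Lecture Notes in Math. **163**. Springer.

[8] Domb, C. and Pearce, C. J. (1976). Mean number of clusters for percolation processes in two dimensions. *J. Phys. A* **9**.

[9] Dorey, P., Faldella, S., Negro, S. and Tateo, R. (2013). The Bethe ansatz and the Tzitzéica–Bullough–Dodd equation. *Philos. Trans. Roy. Soc. A* **371**.

[10] Doyon, B., Riva, V. and Cardy, J. (2006). Identification of the stress-energy tensor through conformal restriction in SLE and related processes. *Comm. Math. Phys.* **268**.

[11] Du, H., Gao, Y., Li, X. and Zhuang, Z. (2024). Sharp asymptotics for arm probabilities in critical planar percolation. *Comm. Math. Phys.* **405**. arXiv:2205.15901.

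[12] Dubédat, J. (2006). Euler integrals for commuting SLEs. *J. Stat. Phys.* **123**.

[13] Fendley, P. and Saleur, H. (1992). $N=2$ supersymmetry, Painlevé III and exact scaling functions in 2D polymers. *Nuclear Phys. B* **388**.

[14] Garban, C., Pete, G. and Schramm, O. (2013). Pivotal, cluster, and interface measures for critical planar percolation. *J. Amer. Math. Soc.* **26**.

[15] Garban, C., Pete, G. and Schramm, O. (2018). The scaling limits of near-critical and dynamical percolation. *J. Eur. Math. Soc.* **20**.

[16] Kesten, H. (1982). *Percolation Theory for Mathematicians.* Birkhäuser.

[17] Kesten, H. (1987). Scaling relations for 2D-percolation. *Comm. Math. Phys.* **109**.

[18] Nolin, P. (2008). Critical exponents of planar gradient percolation. *Ann. Probab.* **36**.

[19] Nolin, P. (2008). Near-critical percolation in two dimensions. *Electron. J. Probab.* **13**.

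[20] Schramm, O., Sheffield, S. and Wilson, D. B. (2009). Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* **288**.

[21] Schramm, O. and Smirnov, S. (2011). On the scaling limits of planar percolation. *Ann. Probab.* **39**.

[22] Seaton, K. A. (2001). An exact universal amplitude ratio for percolation. *J. Phys. A* **34**.

[23] Smirnov, S. (2001). Critical percolation in the plane: Conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* **333**.

[24] Smirnov, S. and Werner, W. (2001). Critical exponents for two-dimensional percolation. *Math. Res. Lett.* **8**.

[25] Sykes, M. F. and Essam, J. W. (1964). Exact critical percolation probabilities for site and bond problems in two dimensions. *J. Math. Phys.* **5**.

[26] Zamolodchikov, Al. B. (1994). Painlevé III and 2D polymers. *Nuclear Phys. B* **432**.

[27] Zhang, Y. A singularity at the criticality for the free energy in percolation. arXiv:math/0301160.
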